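\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\a}{\mathbf{a}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\indc}{\mathbf{1}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\var}{var}

\title{Optimal rate of convergence in the hydrodynamic limit\\ for gradient interface models}
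\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the rate of convergence in the hydrodynamic limit of the uniformly convex $\nabla\phi$ interface model. For the Dirichlet problem with a $C^{1,1}$ potential, a $C^{1,1}$ domain and $H^2$ data, the $L^2$ error is of order $\ep$ in dimension $d\geq3$ and of order $\ep|\log\ep|^{1/2}$ in dimension $d=2$. We prove matching upper and lower bounds, with Gaussian concentration at scale $\ep^{d/2}$. This doubles the exponent obtained by Armstrong and Dario under the same hypotheses. We also show that the Hessian of the surface tension is globally Lipschitz, although the second derivative of the potential is only bounded and measurable.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and informal summary of main results}

In the $\nabla\phi$ model, an interface is a height function $\phi:\Zd\to\R$, and each edge $\{x,y\}$ contributes $V(\phi(y)-\phi(x))$ to its energy. Throughout, $d\geq2$ and $V\in C^{1,1}(\R)$ is an even function with
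\begin{equation}\label{e.V}
0<c_-\leq V''\leq c_+<\infty\quad\text{almost everywhere.}
\end{equation}
The interface evolves according to the Langevin dynamic
\begin{equation}\label{e.langevin}
d\phi(t,x)=\sum_{y\sim x}V'(\phi(t,y)-\phi(t,x))\,dt+\sqrt2\,dB_t(x),
\end{equation}
where the $B(x)$ are independent two-sided Brownian motions. Funaki and Spohn~\cite{FS} proved that, after a diffusive rescaling to the lattice $\ep\Zd$, solutions of~\eqref{e.langevin} converge to solutions of
\begin{equation}\label{e.hom}
\partial_t\bar u-\nabla\cdot D_p\bar\sigma(\nabla\bar u)=0.
\end{equation}
The function $\bar\sigma$ is the \emph{surface tension}; see~\eqref{e.sigma}.

Armstrong and Dario~\cite{AD} treated this limit as a problem in nonlinear stochastic homogenization. They bounded the $L^2$ error in the Dirichlet problem by $\ep^{1/2}$, with an extra factor $|\log\ep|^{1/2}$ when $d=2$. They predicted that the optimal exponent is $1$, and proposed to reach it through estimates on the corrector of the linearized equation. The present article proves this prediction without strengthening their hypotheses. There are three obstacles.
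\begin{itemize}
\item \emph{The potential is rough.} The linearized equation has coefficients $V''(\nabla\phi)$. Applying a concentration inequality to its solutions produces $V'''$, which is only a distribution.
\item \emph{The profile is rough.} Up to the boundary, we control only $\partial_t\bar u$ and $\nabla^2\bar u$, and only in $L^2$.
\item \emph{There is a boundary layer.} Cutting off the corrector near the boundary costs $\ep^{1/2}$. The maximum principle does better, but it loses a power of $|\log\ep|$ because the corrector is unbounded.
\end{itemize}

\subsection{The main results}

We use the setting of~\cite[Theorem 1.1]{AD}. Let $D\subseteq\R^d$ be a bounded $C^{1,1}$ domain, and put $I:=(-1,0)$, $Q:=I\times D$ and $D^\ep:=D\cap\ep\Zd$. A function $f\in H^2(Q)$ is extended to a compactly supported element of $H^2(\R^{1+d})$ by a fixed bounded extension operator, and $\tilde f_\ep(t,x)$ is the average of $f(t,\cdot)$ over $x+[-\ep,\ep]^d$. Let $u^\ep$ solve
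\begin{equation}\label{e.uep}
du^\ep(t,x)=\frac1\ep\sum_{y\in\ep\Zd,\,|y-x|=\ep}V'\Bigl(\frac{u^\ep(t,y)-u^\ep(t,x)}{\ep}\Bigr)dt+\sqrt2\,\ep\,dB_{t/\ep^2}(x/\ep)\quad\text{in }I\times D^\ep,
\end{equation}
with $u^\ep=\tilde f_\ep$ when $t=-1$ or $x\notin D^\ep$. We regard $u^\ep(t,\cdot)$ as constant on the cubes of side $\ep$ centered at the points of $\ep\Zd$. Let $\bar u$ solve~\eqref{e.hom} in $Q$, with $\bar u=f$ on the parabolic boundary. The symbol $\O_2(K)$ stands for a nonnegative random variable $X$ such that $\E[\exp(X^2/K^2)]\leq2$.

\begin{theorem}[Hydrodynamic limit with the optimal rate]\label{t.upper}
There is a constant $C(d,c_-,c_+,D)<\infty$ such that, for every $f\in H^2(Q)$ and $\ep\in(0,1)$,
\[
\|u^\ep-\bar u\|_{L^2(Q)}\leq C\bigl(1+\|f\|_{H^2(Q)}\bigr)\,\ep\bigl(1+|\log\ep|^{\frac12}\indc_{\{d=2\}}\bigr)+\O_2\bigl(C\ep^{\frac d2}\bigr).
\]
\end{theorem}

No choice of potential, boundary condition or deterministic approximation gives a better rate.

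\begin{theorem}[Matching lower bound]\label{t.lower}
There are constants $c>0$ and $C<\infty$, depending on $d,c_-,c_+,D$, such that, for every $f\in H^2(Q)$, every $\ep\in(0,c)$ and every deterministic $g\in L^2(Q)$,
\[
\|u^\ep-g\|_{L^2(Q)}\geq c\,\ep\bigl(1+|\log\ep|^{\frac12}\indc_{\{d=2\}}\bigr)-\O_2\bigl(C\ep^{\frac d2}\bigr).
\]
\end{theorem}

\begin{remark}
\begin{enumerate}
\item In particular, the estimate of~\cite[Theorem 1.1]{AD} holds with $\ep$ in place of $\ep^{1/2}$ and with the same Gaussian integrability. That result is written with a lattice norm. Our proof bounds this norm too, with $\bar u$ discretized by averaging over the lattice cubes.
\item The lower bound comes from the fluctuations of $u^\ep$. We do not determine whether the logarithm is needed in the estimate of $\E[u^\ep]-\bar u$ when $d=2$.
\end{enumerate}
\end{remark}

The last result concerns the surface tension. Armstrong and Wu~\cite{AW} proved that $\bar\sigma\in C^{2,\beta}$ for a small $\beta>0$ when $V''$ is H\"older continuous. Under~\eqref{e.V} alone, it is shown in~\cite{AD} that $\bar\sigma\in C^2$, with a local modulus of continuity which depends on $V$.

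\begin{theorem}[$C^{2,1}$-regularity of the surface tension]\label{t.sigma}
Under~\eqref{e.V}, there is a constant $C(d,c_-,c_+)<\infty$ such that
\[
|D_p^2\bar\sigma(p)-D_p^2\bar\sigma(p')|\leq C|p-p'|\qquad\text{for all }p,p'\in\R^d.
\]
\end{theorem}

\subsection{Background}

\subsubsection{Random surfaces}
The hydrodynamic limit of~\cite{FS} was extended to Dirichlet boundary conditions by Nishikawa~\cite{Nis}, to certain nonconvex potentials by Deuschel, Nishikawa and Vignaud~\cite{DNV}, and to degenerate convex potentials by Dario~\cite{Dar}. The equilibrium fluctuations were identified by Naddaf and Spencer~\cite{NS} and by Giacomin, Olla and Spohn~\cite{GOS}. For recent progress on nonconvex potentials, see Buchholz, Cotar and Schweiger~\cite{BCS}. Miller~\cite{Mil} showed that, in two dimensions, the difference of two coupled equilibrium fields is approximately harmonic away from the boundary; Section~\ref{s.boundary} is related in spirit. To our knowledge, the rate of~\cite{AD} is the best one previously available for~\eqref{e.uep}.

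\subsubsection{Quantitative stochastic homogenization}
Gloria and Otto~\cite{GO} obtained optimal corrector bounds for linear elliptic equations by combining a concentration inequality with deterministic regularity; see also~\cite{GNO}. For nonlinear elliptic equations, algebraic rates go back to Armstrong and Smart~\cite{AS}, and the linearized equation is studied in~\cite{AFK,FN,CG}. The closest analogue of Theorem~\ref{t.upper} is due to Fischer and Neukamm~\cite{FN}. They prove the optimal rate in the whole space, assuming small-scale regularity of the operator, and half of that rate in bounded domains. Linear parabolic equations are treated in~\cite{ABM}, by Geng and Shen~\cite{GS} in the periodic case, and by Geng and Xu~\cite{GX}, who obtain sharp estimates in the random case.

\subsection{Outline of the proof}

We use two facts which are also central to~\cite{AD}. The difference of two dynamics driven by the same noise solves a linear parabolic equation, as observed in~\cite{FS}. So does the derivative of a dynamic with respect to the noise.

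\subsubsection{The linearized corrector}
Section~\ref{s.corrector} shows that space-time averages of the linearized flux decay at the rate $R^{-d/2}$. The scheme is that of~\cite{GO,FN}. To handle $V'''$, we note that it is only ever integrated in time against gradients of solutions of lattice equations, and these have one time derivative. An estimate of Davie~\cite{Dav} controls such integrals in terms of $\|V''\|_{L^\infty}$. This makes quantitative the smoothing by the noise which was used in~\cite{AD} to prove that $\bar\sigma\in C^2$.

\subsubsection{The two-scale expansion}
In Section~\ref{s.twoscale} we work on a large torus, with a forcing term chosen so that a prescribed profile solves the homogenized equation. We split the corrector into dyadic frequency bands. In the band of wavelength $R$, we average over the slopes of the profile seen within distance $R$. The errors from different bands are orthogonal in probability, and this gives the exact power of the logarithm. The construction borrows from Bony's paraproduct~\cite{Bony}, from smoothing in the slow variable~\cite{ZP}, and from the parabolic flux correctors of~\cite{GS}.

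\subsubsection{The boundary layer}
In Section~\ref{s.boundary} we pin a dynamic to its own expectation outside a domain. We prove that this changes the expected height by at most a constant, in every dimension $d\geq2$. The proof is an approximate maximum principle for expectations, iterated over the dyadic distances to the boundary. It needs neither boundary correctors nor stationarity.

The remaining mismatch in the boundary conditions is deterministic. In Section~\ref{s.proof} we remove it with the ordinary maximum principle, a route suggested for scalar nonlinear equations in~\cite{WXZ}, and prove Theorems~\ref{t.upper} and~\ref{t.lower}. Theorem~\ref{t.sigma} is proved in Section~\ref{s.sigma}.

\subsection{Convention for constants}
The constants $c,C$ may change at each occurrence. They depend on $d,c_-,c_+$, on the integrability exponents in use, on the constant $\kappa$ in Section~\ref{s.boundary}, and on $D$ in Section~\ref{s.proof}. They never depend on the size of the torus or on a slope.

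\section{Notation and preliminary results}

\subsection{Notation}

We work on $\Zd$ or on the torus $\T:=(\Z/L\Z)^d$ with $L$ large. Functions on $\T$ are identified with periodic functions on $\Zd$. We set
\[
\nabla_iu(x):=u(x+e_i)-u(x),\qquad\nabla\cdot g(x):=\sum_{i=1}^d\bigl(g_i(x)-g_i(x-e_i)\bigr),\qquad\Delta:=\nabla\cdot\nabla.
\]
The derivatives of $V$ act on vectors componentwise, and $V''(\xi)$ is viewed as a diagonal matrix. The drift in~\eqref{e.langevin} is then $\nabla\cdot V'(\nabla\phi)$.

For $z=(t,x)$, let $|z|:=\max(|t|^{1/2},|x|_\infty)$; on the torus we use the quotient distance. We write $\Lambda_r(x):=\{y:|y-x|_\infty\leq r\}$, $Q_r(z):=\{z':|z'-z|\leq r\}$ and $Q_r:=Q_r(0)$. These cylinders extend in both directions of time. The symbol $\int$ without a domain denotes integration in time and summation in space. Norms $\underline L^q$ are normalized by the volume, and $\|X\|_q:=\E[|X|^q]^{1/q}$. We put
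\[
\mu(r):=\log^{\frac12}(2+r)\ \text{ if }d=2,\qquad\mu(r):=1\ \text{ if }d\geq3.
\]

The surface tension is
\begin{equation}\label{e.sigma}
\bar\sigma:=\lim_{L\to\infty}\sigma_L,\qquad\sigma_L(p):=-\frac1{L^d}\log\frac{\mathsf Z_p}{\mathsf Z_0},\qquad\mathsf Z_p:=\int_{\{\sum_\T\phi=0\}}\exp\Bigl(-\sum_{x\in\T}\sum_{i=1}^dV(p_i+\nabla_i\phi(x))\Bigr)d\phi.
\end{equation}
The limit exists and satisfies $c\,\mathrm{Id}\leq D_p^2\bar\sigma\leq C\,\mathrm{Id}$, and $D_p\sigma_L\to D_p\bar\sigma$ locally uniformly~\cite{FS,DGI,GOS}.

\emph{We may assume that $V$ is smooth, with bounded derivatives of every order $\geq2$}, as long as the estimates depend on $V$ only through $c_\pm$. Indeed, convolution with an even mollifier of width $\delta$ preserves~\eqref{e.V}. It changes $V$ and $\bar\sigma$ by at most $C\delta^2$, and hence changes $V'$ and $D_p\bar\sigma$ by at most $C\delta$. By the energy estimate, the corresponding $u^\ep$ and $\bar u$ converge in $L^2(Q)$ as $\delta\to0$, and the three theorems pass to the limit.

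\subsection{Parabolic equations and regularity}

An \emph{environment} is a measurable field $\a(t,x)$ of diagonal matrices with diagonal entries in $[c_-,c_+]$. A function $w$ is \emph{caloric} if $\partial_tw=\nabla\cdot\a\nabla w$, and \emph{backward caloric} if $-\partial_tw=\nabla\cdot\a\nabla w$. The heat kernel $P_\a(z;z')$ on $\Zd$, extended by zero to $t<t'$, is caloric in $z$ and backward caloric in $z'$ away from $z=z'$.

We use the following classical estimates. Their lattice versions are collected in~\cite[Section 2.4]{AD}; for (iii) and (iv), see~\cite[Appendix B]{GOS} and~\cite{DD}.

\begin{proposition}\label{p.linear}
There are exponents $\alpha,\gamma_0\in(0,1)$, depending on $d,c_\pm$, such that the following hold for every environment and every $r\geq4$.
\begin{enumerate}
\item[(i)] \emph{(Caccioppoli)} If $\partial_tw-\nabla\cdot\a\nabla w=h$ in $Q_{2r}$, then $\|\nabla w\|_{L^2(Q_r)}\leq Cr^{-1}\|w\|_{L^2(Q_{2r})}+Cr\|h\|_{L^2(Q_{2r})}$.
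\item[(ii)] \emph{(Meyers)} If $\partial_tw-\nabla\cdot\a\nabla w=\nabla\cdot g$ in $Q_{2r}$, then $\|\nabla w\|_{\underline L^{2+\gamma_0}(Q_r)}\leq Cr^{-1}\|w\|_{\underline L^2(Q_{2r})}+C\|g\|_{L^\infty(Q_{2r})}$.
\item[(iii)] \emph{(De Giorgi--Nash)} If $w$ is caloric in $Q_{2r}$ and $z,z'\in Q_r$, then $|w(z)-w(z')|\leq C\bigl(\frac{1+|z-z'|}r\bigr)^\alpha\sup_{Q_{2r}}|w|$.
\item[(iv)] \emph{(Nash--Aronson)} For $s\geq0$,
\[
P_\a((t,x);(t-s,y))\leq C(1+s)^{-\frac d2}\exp\Bigl(-\frac{|x-y|}{C\sqrt{1+s}}\Bigr),
\]
and the left side is at least $c(1+s)^{-d/2}$ when $|x-y|\leq\sqrt s$.
\end{enumerate}
\end{proposition}

For an environment on the torus, let $P^\T$ be the periodic heat kernel. It satisfies
\begin{equation}\label{e.PT}
|P^\T(z;z')-L^{-d}\indc_{\{t\geq t'\}}|\leq C(1+|z-z'|)^{-d}.
\end{equation}
For $t-t'\leq2L^2$, this follows by periodizing (iv). At later times, the Poincar\'e inequality and the semigroup property bound the left side by $CL^{-d}e^{-c(t-t')/L^2}$. Consequently, if $R\geq4$ and $r:=|z'-z_0|\geq8R$, then
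\begin{equation}\label{e.PTosc}
\osc_{Q_{2R}(z_0)}P^\T(\cdot\,;z')\leq C(R/r)^\alpha r^{-d}.
\end{equation}
To see this, apply (iii) in $Q_{r/2}(z_0)$ to $P^\T$ if $r\leq L$, and to $P^\T-L^{-d}\indc_{\{t\geq t'\}}$ if $r>L$. In the second case the indicator is constant on the cylinder.

\begin{lemma}\label{l.response}
Let $\partial_t\zeta-\nabla\cdot\a\nabla\zeta=\sqrt2h$ in $\R\times\T$, with $\nabla\zeta$ bounded and $\|h\|_{L^2}\leq1$. Then, for every $z_0$,
\[
\|\nabla\zeta\|_{L^2(Q_R(z_0))}\leq CR\quad(R\geq1),\qquad\osc_{Q_R(z_0)}\zeta\leq C\mu(R)\quad(1\leq R\leq L).
\]
\end{lemma}

\begin{proof}
We may take $z_0=0$ and $R\geq4$. Let $\zeta_1:=\sqrt2\int_{Q_{8R}}P^\T(\cdot\,;z')h(z')\,dz'$. Its source acts during a time $CR^2$, so the energy estimate gives $\|\nabla\zeta_1\|_{L^2}\leq CR$. If $R\leq L$, then~\eqref{e.PT} and the Cauchy--Schwarz inequality give $|\zeta_1|\leq C\mu(R)$ on $Q_R$.

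The increments of $\zeta$ are given by Duhamel's formula started from $-\infty$, since $\nabla\zeta$ is bounded and $P^\T$ converges to a constant. Hence~\eqref{e.PTosc} yields
\[
\osc_{Q_{2R}}(\zeta-\zeta_1)\leq C\Bigl(\int_{|z'|\geq8R}R^{2\alpha}|z'|^{-2d-2\alpha}\,dz'\Bigr)^{\frac12}\leq CR^{1-\frac d2}.
\]
As $\zeta-\zeta_1$ is caloric in $Q_{8R}$, the Caccioppoli inequality finishes the proof.
\end{proof}

\subsection{Gaussian concentration}

For a square-integrable function $h$ of space and time, let $\partial_hX$ be the derivative of a random variable $X$ when $B$ is shifted in the direction $\int_0^\cdot h$. Then $|\partial X|:=\sup_{\|h\|_{L^2}\leq1}|\partial_hX|$ is the norm of the Malliavin derivative. We use the standard inequalities (see~\cite{Pis,Bog})
\begin{equation}\label{e.gauss}
\|X-\E[X]\|_q\leq C\sqrt q\,\bigl\||\partial X|\bigr\|_q\quad(q\geq2),\qquad\var[X]\geq\sup_{\|h\|_{L^2}\leq1}\E[\partial_hX]^2.
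\end{equation}
In particular, $|\partial X|\leq K$ implies $|X-\E[X]|\leq\O_2(CK)$. The variables to which we apply~\eqref{e.gauss} are Lipschitz functions of $h$, with a deterministic constant which may depend on $L$ and on the mollification of $V$. This is because they come from finite systems with additive noise and smooth drift, which are exponentially contracting modulo constants.

\subsection{Regularization by the noise}

A \emph{cell} is a set $\square=(s,s+1)\times\{x\}$. We put $\square^+:=(s,s+1)\times\Lambda_1(x)$ and $[g]_\square:=\|g(\cdot,x)\|_{H^1(s,s+1)}$, so that $[gg']_\square\leq C[g]_\square[g']_\square$. Finite differences are bounded operators, and therefore
\begin{equation}\label{e.cell}
\pm\partial_tw-\nabla\cdot\a\nabla w=k\ \text{ in }\square^+\quad\Longrightarrow\quad[\nabla w]_\square\leq C\|\nabla w\|_{L^2(\square^+)}+C\|k\|_{L^2(\square^+)}.
\end{equation}

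Davie~\cite[Proposition 2.1]{Dav} proved the following. If $\mathsf B$ is a real Brownian motion and $G:[0,1]\times\R\to[-1,1]$ is Borel, then, for every $y\in\R$ and every even integer $q\geq2$,
\begin{equation}\label{e.davie}
\E\Bigl[\Bigl(\int_0^1\bigl(G(t,\mathsf B_t+y)-G(t,\mathsf B_t)\bigr)dt\Bigr)^q\Bigr]\leq C^q(q/2)!\,|y|^q,
\end{equation}
with $C$ an absolute constant.

\begin{lemma}\label{l.davie}
Let $dX_t=b_t\,dt+2\,d\mathsf B_t$ on $[0,1]$, where $\mathsf B$ is a Brownian motion for a filtration to which $X$ and $b$ are adapted. Suppose that $\E[b]\in L^1(0,1)$ and that $|b_t-\E[b_t]|\leq\O_2(M)$ for almost every $t$, with $M\geq1$. Then
\[
K:=\sup_{\|g\|_{H^1(0,1)}\leq1}\Bigl|\int_0^1V'''(X_t)g(t)\,dt\Bigr|\leq\O_2(CM).
\]
\end{lemma}

\begin{proof}
Let $A_s:=\int_0^sV'''(X_t)\,dt$. An integration by parts gives $K\leq C|A_1|+C\|A\|_{L^2(0,1)}$. By Jensen's inequality, it is enough to show that $|A_s|\leq\O_2(CM)$ for each $s$.

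If $b$ is deterministic, we condition on $X_0$ and apply~\eqref{e.davie} to $G(t,y)=c_+^{-1}V''(X_0+\int_0^tb+2y)\indc_{\{t\leq s\}}$. Dividing by $|y|^q$ and letting $y\to0$ gives $\P[|A_s|>\lambda]\leq Ce^{-c_0\lambda^2}$, with $c_0$ depending only on $c_+$.

In general, let $\tilde b:=b-\E[b]$, and switch $\tilde b$ off once $\int_0^t\tilde b^2$ reaches a level $k$. Girsanov's theorem removes this stopped drift under a measure $\mathbb Q$ which satisfies $\E_{\mathbb Q}[(d\P/d\mathbb Q)^2]\leq e^{k/4}$. By the first case and the Cauchy--Schwarz inequality,
\[
\P[|A_s|>\lambda]\leq\P\bigl[\|\tilde b\|_{L^2(0,1)}^2\geq k\bigr]+Ce^{k/8-c_0\lambda^2/2}\leq2e^{-k/M^2}+Ce^{k/8-c_0\lambda^2/2}.
\]
We conclude by taking $k=c_0\lambda^2$.
\end{proof}

Because of the supremum in the definition of $K$, the lemma applies to random functions $g$ which are not adapted.

\section{The linearized corrector}\label{s.corrector}

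In this section we define the corrector and its derivative with respect to the slope. We estimate the sensitivity of this derivative to the noise in terms of the moments of its gradient, and then bound those moments.

\subsection{Definition}

For $p\in\R^d$, the first-order corrector $\phi_p$ is the solution of
\[
d\phi_p=\nabla\cdot V'(p+\nabla\phi_p)\,dt+\sqrt2\,dB\quad\text{in }\R\times\T
\]
which has a stationary gradient and the same spatial average as $\sqrt2B_t$. Two solutions with equal spatial averages approach each other at the rate $e^{-ct/L^2}$. We may thus construct $\phi_p$ by starting from a flat profile at time $-n$ and letting $n\to\infty$. The gradient $\nabla\phi_p(t,\cdot)$ depends only on the increments of $B$ before time $t$, and its law is the Gibbs measure appearing in~\eqref{e.sigma}. In particular,
\[
\E[\phi_p]=0\qquad\text{and}\qquad\E[V'(p+\nabla\phi_p)]=D_p\sigma_L(p).
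\]
The same contraction justifies differentiating with respect to $p$ and to the noise.

Fix $p$ and a unit vector $e$, and let $\a:=V''(p+\nabla\phi_p)$. The \emph{linearized corrector} $\psi:=e\cdot D_p\phi_p$ is the bounded solution with zero spatial average of
\begin{equation}\label{e.psi}
\partial_t\psi=\nabla\cdot(\a\,\Xi),\qquad\Xi:=e+\nabla\psi.
\end{equation}
It is stationary and centered. The moments $M_q:=\|\Xi(0)\|_q$ are finite, although they may a priori depend on $L$.

For $\|h\|_{L^2}\leq1$, the derivative $\zeta:=\partial_h\phi_p$ satisfies the hypotheses of Lemma~\ref{l.response}. Moreover,
\begin{equation}\label{e.dpsi}
\partial_t(\partial_h\psi)-\nabla\cdot\a\nabla(\partial_h\psi)=\nabla\cdot\bigl((\partial_h\a)\Xi\bigr),\qquad\partial_h\a_i=V'''(p_i+\nabla_i\phi_p)\nabla_i\zeta.
\end{equation}
Lemma~\ref{l.response} gives $|\nabla\zeta|\leq C$. By~\eqref{e.gauss}, Lemma~\ref{l.davie} therefore applies to $p_i+\nabla_i\phi_p$ on every cell, with $M=C$. We let $K_\square\leq\O_2(C)$ be the sum over $i$ of the resulting variables.

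\subsection{Sensitivity estimates}

We say that a deterministic vector field $g$ is an \emph{$R$-test field} if it is supported in $Q_R$ and $|g|+|\partial_tg|\leq R^{-d-2}$. Define $q_0$ by $\frac1{q_0}+\frac1{2+\gamma_0}=\frac12$.

\begin{lemma}\label{l.sens}
Let $q_0\leq q<q'$. For $4\leq R\leq L$, every $R$-test field $g$ and every $y\in\T$,
\begin{align}
\Bigl\|\int g\cdot\bigl(\a\Xi-\E[\a\Xi]-\nabla\psi\bigr)\Bigr\|_q&\leq CR^{-\frac d2}M_{q'},\label{e.sens1}\\
\|\psi(0,y)-\psi(0,0)\|_q&\leq C\log(2+|y|)M_{q'}.\label{e.sens2}
\end{align}
\end{lemma}

\begin{proof}
We use cells with integer endpoints, and fix $h$ with $\|h\|_{L^2}\leq1$. None of the upper bounds below depends on $h$.

\smallskip
\textit{Step 1. The contribution of one scale.} Let $\Theta_\square:=K_\square[\Xi]_\square$. By H\"older's inequality and~\eqref{e.cell}, applied to $e\cdot x+\psi$, we have $\|\Theta_\square\|_q\leq CM_{q'}$. Given $z_0$ and $r\geq1$, let $n_r\leq Cr^{d+2}$ be the number of cells in $Q_{2r}(z_0)$, and set
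\[
\Theta_r:=\Bigl(\frac1{n_r}\sum_{\square\subseteq Q_{2r}(z_0)}\Theta_\square^{q_0}\Bigr)^{1/q_0},\qquad\text{so that}\qquad\|\Theta_r\|_q\leq CM_{q'}.
\]
Lemma~\ref{l.response} and~\eqref{e.cell} give $\sum_{\square\subseteq Q_{2r}(z_0)}[\nabla\zeta]_\square^2\leq Cr^2$. Thus, for any collection $A$ of cells in $Q_{2r}(z_0)$ and any vector field $G$, H\"older's inequality gives
\begin{equation}\label{e.holder}
\sum_{\square\in A}\Bigl|\int_\square G\cdot(\partial_h\a)\Xi\Bigr|\leq C\sum_{\square\in A}\Theta_\square[\nabla\zeta]_\square[G]_\square\leq Cr^{2+\frac d2}\Theta_r\Bigl(\frac1{n_r}\sum_{\square\in A}[G]_\square^{2+\gamma_0}\Bigr)^{\frac1{2+\gamma_0}}.
\end{equation}
Let the \emph{shell} $A_r$ consist of the cells which meet $Q_r(z_0)\setminus Q_{r/2}(z_0)$. Suppose that $r\geq128$, and that $v$ is backward caloric with $|v|\leq m$ in $Q_{2r}(z_0)\setminus Q_{r/4}(z_0)$. Cover the shell and its neighboring cells by a bounded number of cylinders of radius $r/16$. The Meyers estimate, \eqref{e.cell} and~\eqref{e.holder} then give
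\begin{equation}\label{e.shell}
\sum_{\square\in A_r}\Bigl|\int_\square\nabla v\cdot(\partial_h\a)\Xi\Bigr|\leq Cm\,r^{1+\frac d2}\Theta_r.
\end{equation}
This includes the case $r\geq L$, because the averages of a nonnegative periodic function over a large box and over $\T$ are comparable.

\smallskip
\textit{Step 2. Proof of~\eqref{e.sens1}.} Let $X:=\int g\cdot(\a\Xi-\nabla\psi)$ and $\tilde g:=(\a-\mathrm{Id})g$. The function
\[
v(z'):=-\int\nabla_xP^\T(z;z')\cdot\tilde g(z)\,dz
\]
solves $-\partial_tv-\nabla\cdot\a\nabla v=\nabla\cdot\tilde g$. It vanishes for large times and decays exponentially as $t\to-\infty$. Testing~\eqref{e.dpsi} with $v$ gives
\[
\partial_hX=\int(g+\nabla v)\cdot(\partial_h\a)\Xi.
\]
The energy estimate gives $\sup_t\|v(t,\cdot)\|_{L^2(\T)}^2\leq CR^{-d-2}$, and so $\|v\|_{\underline L^2(Q_{128R})}\leq CR^{-d-1}$. By the Meyers estimate, $\|\nabla v\|_{\underline L^{2+\gamma_0}(Q_{64R})}\leq CR^{-d-2}$. By~\eqref{e.cell} and~\eqref{e.holder}, the cells in $Q_{32R}$ therefore contribute at most $CR^{-d/2}\Theta_{32R}$.

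For $|z'|\geq8R$, the Caccioppoli inequality and~\eqref{e.PTosc} give
\[
|v(z')|\leq CR^{-1}\osc_{Q_{2R}}P^\T(\cdot\,;z')\leq CR^{-1}(R/|z'|)^\alpha|z'|^{-d}.
\]
We apply~\eqref{e.shell} with $r=2^kR$, $k\geq5$. Since $d\geq2$, we obtain
\[
|\partial X|\leq C\sum_{k\geq5}R^{-1}2^{-k\alpha}(2^kR)^{1-\frac d2}\Theta_{2^kR}\leq CR^{-\frac d2}\sum_{k\geq5}2^{-k\alpha}\Theta_{2^kR}.
\]
Now~\eqref{e.sens1} follows from~\eqref{e.gauss}.

\smallskip
\textit{Step 3. Proof of~\eqref{e.sens2}.} For $X:=\psi(0,y)-\psi(0,0)$, Duhamel's formula gives
\[
\partial_hX=-\int\nabla v\cdot(\partial_h\a)\Xi,\qquad v:=P^\T((0,y);\cdot)-P^\T((0,0);\cdot).
\]
Let $R:=\max(|y|_\infty,4)$. By~\eqref{e.PTosc} and~\eqref{e.shell}, the shell of radius $2^kR$ around the origin, with $k\geq5$, contributes at most $C2^{-k\alpha}\Theta_{2^kR}$.

For the remaining cells we treat the two kernels separately, using for each one the dyadic shells around its pole. By~\eqref{e.PT} and~\eqref{e.shell}, a shell of radius $r\in[128,CR]$ contributes at most $Cr^{1-d/2}\Theta_r\leq C\Theta_r$. There are at most $C\log R$ such shells. A bounded number of cells are left, and on these $[\nabla P^\T]_\square\leq C$. Hence $\||\partial X|\|_q\leq C(\log R)M_{q'}$, and~\eqref{e.gauss} gives~\eqref{e.sens2}.
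\end{proof}

\subsection{Moment bounds and decay of the averages of the flux}

The two-scale expansion will be built from the centered stationary vector field
\[
Z_p:=V'(p+\nabla\phi_p)-D_p\sigma_L(p)-\nabla\phi_p.
\]

\begin{proposition}\label{p.corrector}
For every $q<\infty$, we have $M_q\leq C$. Moreover, for all $p,p'\in\R^d$, $4\leq R\leq L$ and every $R$-test field $g$,
\begin{equation}\label{e.clt}
\|Z_p(0)-Z_{p'}(0)\|_2\leq C|p-p'|,\qquad\Bigl\|\int g\cdot(Z_p-Z_{p'})\Bigr\|_2\leq CR^{-\frac d2}|p-p'|.
\end{equation}
\end{proposition}

\begin{proof}
Let $q\geq q_0$ and $q':=(1+\alpha/2)q$. The function $e\cdot x+\psi$ is caloric on $\R\times\Zd$ and grows linearly. For every $R\geq16$, we thus have
\[
\Xi(0)=\sum_{y\in\Zd}\nabla_xP_\a((0,0);(-R^2,y))\bigl(e\cdot y+\psi(-R^2,y)-\psi(-R^2,0)\bigr).
\]
By Proposition~\ref{p.linear}(iii) and (iv), the gradient of the kernel is at most $CR^{-d-\alpha}e^{-|y|/(CR)}$. Together with~\eqref{e.sens2}, this gives
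\[
|\Xi(0)|\leq C_1R^{-\alpha}(R+Y_R),\qquad\text{where}\qquad\|Y_R\|_q\leq C(\log R)M_{q'}.
\]
By Markov's inequality,
\[
\P[|\Xi(0)|>2C_1R]\leq\P[Y_R>R^{1+\alpha}]\leq CR^{-(1+\alpha)q}(\log R)^qM_{q'}^q.
\]
We multiply by $R^{q'-1}$ and integrate, to get $M_{q'}^{q'}\leq C+CM_{q'}^q$. Since $q<q'$ and $M_{q'}<\infty$, it follows that $M_{q'}\leq C$.

Finally, $e\cdot D_pZ_p=\a\Xi-\E[\a\Xi]-\nabla\psi$. Integrating along the segment from $p'$ to $p$ and using~\eqref{e.sens1} gives~\eqref{e.clt}.
\end{proof}

\section{The two-scale expansion}\label{s.twoscale}

This section proves the optimal estimate in the absence of a boundary. Let $\bar v:\R\times\T\to\R$ be deterministic and compactly supported, with $\partial_t\bar v\in L^2$. Set
\begin{equation}\label{e.F}
\xi:=\nabla\bar v,\qquad F:=\partial_t\bar v-\nabla\cdot D_p\sigma_L(\xi).
\end{equation}
Let $\tilde u$ be the solution of
\begin{equation}\label{e.forced}
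d\tilde u=\bigl(\nabla\cdot V'(\nabla\tilde u)+F\bigr)dt+\sqrt2\,dB
\end{equation}
in $\R\times\T$ which equals $\phi_0$ at all sufficiently negative times, and let $m:=\E[\tilde u]$.

\begin{proposition}\label{p.twoscale}
Let $1\leq N\leq L/8$ and $\cN>0$. Assume that
\begin{equation}\label{e.xi}
\|\xi\|_{L^2}\leq N\cN\qquad\text{and}\qquad\|\xi(\cdot+z)-\xi\|_{L^2}\leq|z|\,\cN\quad\text{for every }z.
\end{equation}
Then $\partial_t(m-\bar v)=\nabla\cdot\mathbf g$ for some vector field $\mathbf g$, and
\[
\sup_t\|(m-\bar v)(t,\cdot)\|_{L^2(\T)}+\|\nabla(m-\bar v)\|_{L^2}+\|\mathbf g\|_{L^2}\leq C\mu(N)\cN.
\]
\end{proposition}

\begin{proof}
We write $\partial^\nu$ for a product of forward or backward differences and time derivatives. Its order $|\nu|$ counts each time derivative twice. For $R\geq1$, fix $\eta_R\geq0$ supported in $Q_R$, with $\int\eta_R=1$ and $|\partial^\nu\eta_R|\leq CR^{-d-2-|\nu|}$ for $|\nu|\leq2$.

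\smallskip
\textit{Step 1. Spectral decomposition of the corrector.} Translations of the noise form a strongly continuous unitary representation of $\R\times\T$ on $L^2(\P)$. By the spectral theorem, bounded functions of the frequency $(\omega,k)$ act on stationary fields, with norm at most their supremum. The operators $\partial_t$ and $\nabla_j$ have symbols $i\omega$ and $e^{ik_j}-1$. Set
\[
\lambda(\omega,k):=\Bigl|i\omega+\sum_j|e^{ik_j}-1|^2\Bigr|^{\frac12},
\]
and let $\Pi_{\{\cdots\}}$ denote the spectral projection onto a set of frequencies. We claim that
\begin{equation}\label{e.low}
\|\Pi_{\{\lambda\leq1/R\}}(Z_p-Z_{p'})(0)\|_2\leq CR^{-\frac d2}|p-p'|\qquad(1\leq R\leq L).
\end{equation}
Indeed, if $c$ is small and $cR\geq4$, the Fourier transform of $\eta_{cR}$ has modulus at least $\frac12$ on $\{\lambda\leq1/R\}$. The claim then follows from the second bound in~\eqref{e.clt}. If $cR<4$, it follows from the first.

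In the rest of the proof, $R$ ranges over the powers of $2$ in $[1,N]$. Let $\Pi_1:=\Pi_{\{\lambda>1/2\}}$, let $\Pi_R:=\Pi_{\{1/(2R)<\lambda\leq1/R\}}$ for $R\geq2$, and let $\Pi_*:=\mathrm{Id}-\sum_R\Pi_R$. The ranges of the $\Pi_R$ are closed and invariant under translations. They are orthogonal to each other and to the constants. Define the stationary vector fields
\[
S_p^R:=(\partial_t-\Delta)^{-1}\Pi_R(Z_p-Z_0).
\]
For $|\nu|\leq2$, the symbol of $\partial^\nu(\partial_t-\Delta)^{-1}\Pi_R$ is bounded by $CR^{2-|\nu|}$. Hence~\eqref{e.clt} and~\eqref{e.low} give
\begin{equation}\label{e.S}
\|\partial^\nu(S_p^R-S_{p'}^R)(z)\|_2\leq CR^{2-|\nu|-\frac d2}|p-p'|\qquad(|\nu|\leq2).
\end{equation}
The stationary field $\chi_p:=\phi_p-\phi_0$ solves $(\partial_t-\Delta)\chi_p=\nabla\cdot(Z_p-Z_0)$. It follows that $\Pi_R\chi_p=\nabla\cdot S_p^R$. The symbol of $\nabla(\partial_t-\Delta)^{-1}\nabla\cdot$ is bounded, so~\eqref{e.low} also gives
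\begin{equation}\label{e.rem}
\|\Pi_*\nabla\chi_p(z)\|_2+\|\Pi_*(Z_p-Z_0)(z)\|_2\leq CN^{-\frac d2}|p|.
\end{equation}

\smallskip
\textit{Step 2. Construction of the expansion.} We define
\[
\Sigma^R(z):=\int\eta_R(z-z')S^R_{\xi(z')}(z)\,dz',\qquad\Sigma:=\sum_R\Sigma^R,\qquad W:=\bar v+\phi_0+\nabla\cdot\Sigma.
\]
The integral is taken in $L^2(\P)$. The field $\Sigma$ is centered, and it has compact support because $S_0^R=0$. It is $C^1$ in time with values in $L^2(\P)$, so it has a version with absolutely continuous paths. In particular, $\E[W]=\bar v$. We introduce the error terms
\[
\cE_1(z):=\nabla(\nabla\cdot\Sigma)(z)-(\nabla\chi_p)(z)\big|_{p=\xi(z)},\qquad\cE_2(z):=(\partial_t-\Delta)\Sigma(z)-(Z_p-Z_0)(z)\big|_{p=\xi(z)}.
\]
Then $\nabla W=\xi+(\nabla\phi_p)|_{p=\xi}+\cE_1$. Since finite differences commute, we also have
\[
\partial_t\nabla\cdot\Sigma=\nabla\cdot\bigl((\partial_t-\Delta)\Sigma+\nabla(\nabla\cdot\Sigma)\bigr).
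\]
By the definition of $Z_p$,
\[
V'(\nabla\phi_0)+Z_p-Z_0+\nabla\chi_p=V'(p+\nabla\phi_p)-D_p\sigma_L(p)+D_p\sigma_L(0).
\]
Combining these three identities, we find that, pathwise,
\begin{equation}\label{e.W}
\partial_t(W-\sqrt2B)=\nabla\cdot V'(\nabla W)+F+\nabla\cdot\cE,\qquad\cE:=V'(\nabla W-\cE_1)-V'(\nabla W)+\cE_1+\cE_2.
\end{equation}
Note that $|\cE|\leq C(|\cE_1|+|\cE_2|)$.

\smallskip
\textit{Step 3. Estimating the error terms.} Fix $z$, let $p:=\xi(z)$, and let $|\nu|=2$. As $\eta_R$ has unit mass,
\[
(\Sigma^R-S_p^R)(\cdot)=\int\eta_R(\cdot-z')\bigl(S^R_{\xi(z')}-S^R_p\bigr)(\cdot)\,dz'.
\]
We apply $\partial^\nu$ with $p$ held fixed, and evaluate at $z$. The product rule and~\eqref{e.S} give
\[
\|\partial^\nu\Sigma^R(z)-\partial^\nu S^R_p(z)\|_2\leq CR^{-\frac d2}\|\xi-\xi(z)\|_{\underline L^2(Q_{3R}(z))}.
\]
The random variable on the left belongs to the range of $\Pi_R$. These variables are therefore orthogonal for different values of $R$. Taking~\eqref{e.rem} into account,
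\[
\E\bigl[|\cE_1(z)|^2+|\cE_2(z)|^2\bigr]\leq C\sum_RR^{-d}\|\xi-\xi(z)\|^2_{\underline L^2(Q_{3R}(z))}+CN^{-d}|\xi(z)|^2.
\]
We integrate in $z$ and use~\eqref{e.xi}:
\begin{equation}\label{e.E}
\E\bigl[\|\cE\|_{L^2}^2\bigr]\leq C\cN^2\sum_RR^{2-d}\leq C\mu(N)^2\cN^2.
\end{equation}

\smallskip
\textit{Step 4. The conclusion.} By~\eqref{e.forced} and~\eqref{e.W}, the difference $w:=\tilde u-W$ solves $\partial_tw=\nabla\cdot(\a\nabla w-\cE)$ for some environment $\a$. It vanishes at sufficiently negative times. The energy estimate gives $\sup_t\|w(t,\cdot)\|_{L^2(\T)}+\|\nabla w\|_{L^2}\leq C\|\cE\|_{L^2}$. Since $\E[w]=m-\bar v$, the proposition follows from~\eqref{e.E}, with $\mathbf g:=\E[\a\nabla w-\cE]$.
\end{proof}

\section{The boundary layer}\label{s.boundary}

In this section, $U\subseteq\Lambda_{L/4}(0)$ is a subset of $\Zd$ which satisfies, for some $\kappa>0$,
\begin{equation}\label{e.density}
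|\Lambda_r(x)\setminus U|\geq\kappa r^d\qquad\text{for all }x\in\Zd\setminus U\text{ and }r\geq1.
\end{equation}
We put $\cU:=(0,\infty)\times U$, and let $\rho(z)$ be the parabolic distance from $z$ to the complement of $\cU$. After two preliminary lemmas, we show that freezing the fluctuations outside $\cU$ has a bounded effect on the expected height.

\subsection{Preliminary estimates}

For a fixed environment, let $\mathsf X_s$ be the space-time random walk which starts at $z=(t,x)$, runs backward in time, and is at $(t-s,y)$ with probability $P_\a(z;(t-s,y))$. We denote its law by $\mathbf P_z$.

\begin{lemma}\label{l.survival}
There is $\beta(d,c_\pm,\kappa)\in(0,1)$ such that, if $\rho(z)\leq R$ and $1\leq\tau\leq R^2$, then, for every $s>0$,
\[
\mathbf P_z\bigl[\mathsf X_{k\tau}\in\cU\text{ for all integers }0\leq k\leq s/\tau\bigr]\leq C(R^2/s)^\beta.
\]
\end{lemma}

\begin{proof}
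If $t\leq R^2$, the probability vanishes for $s\geq2R^2$. Otherwise there is $x_0\notin U$ with $|x_0-x|_\infty\leq R$. We define stopping times $T_j\in\tau\mathbb N$, starting from $T_0:=0$. Given $T_j$, put $r_j:=R+|\mathsf X_{T_j}-z|$, and let $T_{j+1}-T_j$ be the smallest multiple of $\tau$ which exceeds $4dr_j^2$.

Condition on the walk up to time $T_j$. By~\eqref{e.density} and Proposition~\ref{p.linear}(iv), at time $T_{j+1}$ the walk lies in $\Lambda_{r_j}(x_0)\setminus U$ with probability at least $c$, and the expectation of $r_{j+1}$ is at most $Cr_j$. Since $T_j\leq r_j^2$, the probability in the statement is at most $(1-c)^j+C^jR/\sqrt s$. For large $s/R^2$, we take $j$ to be the integer part of a small multiple of $\log(s/R^2)$.
\end{proof}

\begin{lemma}\label{l.dirichlet}
Let $u$ solve~\eqref{e.forced} in $\cU$, with a deterministic forcing term and deterministic values outside $\cU$. Then $|\partial u(z)|\leq C\mu(\rho(z))$.
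\end{lemma}

\begin{proof}
Let $P^U$ be the heat kernel of the environment $V''(\nabla u)$, killed outside $U$. Then
\begin{equation}\label{e.du}
\partial_hu(z)=\sqrt2\int_\cU P^U(z;z')h(z')\,dz'.
\end{equation}
Proposition~\ref{p.linear}(iv) bounds the supremum of this kernel at each time, and Lemma~\ref{l.survival} bounds its mass. Thus
\[
|\partial u(z)|^2\leq C\int_0^\infty(1+s)^{-\frac d2}\min\Bigl(1,\frac{1+\rho(z)^2}s\Bigr)^\beta ds\leq C\mu(\rho(z))^2.\qedhere
\]
\end{proof}

\subsection{A maximum principle for the expected height}

\begin{proposition}\label{p.boundary}
Let $\tilde u$ and $m$ be as in Section~\ref{s.twoscale}. Let $\hat u$ solve~\eqref{e.forced} in $\cU$, with the same forcing term and noise, and with $\hat u=m$ outside $\cU$. Then
\[
\sup_\cU|\E[\hat u]-m|\leq C(d,c_-,c_+,\kappa).
\]
\end{proposition}

\begin{proof}
Let $\theta:=\hat u-\tilde u$, $\bar\theta:=\E[\theta]$ and $\theta^\circ:=\theta-\bar\theta$. Then $\bar\theta=0$ outside $\cU$, and $\theta$ is caloric in $\cU$ for the environment
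\[
\a:=\int_0^1V''\bigl(s\nabla\hat u+(1-s)\nabla\tilde u\bigr)ds.
\]
We set $M(R):=\sup_{\{\rho\leq R\}}|\bar\theta|$ and $M:=\sup|\bar\theta|$. The goal is to show that $M\leq C$.

\smallskip
\textit{Step 1. Bounded distances from the boundary.} In $\cU$ we have
\[
\partial_t\bar\theta-\nabla\cdot\E[\a]\nabla\bar\theta=\nabla\cdot\E[\a\nabla\theta^\circ].
\]
By Lemmas~\ref{l.response} and~\ref{l.dirichlet} and by~\eqref{e.gauss}, the right side is bounded by $C\log(2+\rho)$. As $U$ is finite, this shows that $M<\infty$. We represent $\bar\theta$ by the walk in the environment $\E[\a]$, stopped at time $s$ or on leaving $\cU$. Lemma~\ref{l.survival} gives, for $R\geq1$,
\[
M(R)\leq C(R^2/s)^\beta M+Cs\log(2+R+s).
\]
Taking $s$ to be a large multiple of $R^2$, we get
\begin{equation}\label{e.init}
M(R)\leq\tfrac14M+CR^3.
\end{equation}

\smallskip
\textit{Step 2. Concentration of the heat kernel.} From now on, $R$ is larger than a constant. We set
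\[
\delta:=\frac\alpha d,\qquad\gamma:=\frac{\alpha\delta}{d+7},\qquad\tau:=\lfloor R^{2-2\gamma}\rfloor,\qquad\ell:=\sqrt\tau,\qquad r:=R^{1-\delta},
\]
so that $r\ll\ell\ll R$. Fix $z=(t,x)$ with $R\leq\rho(z)\leq R^2$. By Lemmas~\ref{l.response} and~\ref{l.dirichlet} and the Caccioppoli inequality, for $\|h\|_{L^2}\leq1$ and $\zeta\in\{\partial_h\hat u,\partial_h\tilde u\}$,
\begin{equation}\label{e.zeta}
\osc_{Q_{R/2}(z)}\zeta\leq C\log R,\qquad\|\nabla\zeta\|_{L^2(Q_{R/4}(z))}\leq CR^{\frac d2}\log R.
\end{equation}
Let $\a^z$ equal $\a$ in $Q_{R/8}(z)$ and $c_-\mathrm{Id}$ elsewhere, and let $\pi_z(y):=P_{\a^z}(z;(t-\tau,y))$. We claim that, for all $y$ and all $q<\infty$,
\begin{equation}\label{e.pi}
\|\pi_z(y)-\E[\pi_z(y)]\|_q\leq CR^{-d-6\gamma}.
\end{equation}

Let $v$ be the average of $P_{\a^z}((t,x');\cdot)$ over $x'\in\Lambda_r(x)$, and let $w$ be the average of $P_{\a^z}(\cdot\,;(t-\tau,y'))$ over $y'\in\Lambda_r(y)$. Let $X$ be the average of $w(t,\cdot)$ over $\Lambda_r(x)$. Proposition~\ref{p.linear}(iii) and (iv), used in each variable of the kernel, give
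\[
|X-\pi_z(y)|\leq Cr^\alpha\ell^{-d-\alpha}.
\]
On the other hand, Duhamel's formula gives
\[
\partial_hX=-\int_{(t-\tau,t)\times\Lambda_{R/8}(x)}\nabla v\cdot(\partial_h\a)\nabla w.
\]
We partition the domain of integration into cells. The energy estimate and~\eqref{e.cell} give $\sum_\square([\nabla v]_\square^2+[\nabla w]_\square^2)\leq Cr^{-d}$. Each cell is separated by a time at least $\tau/3$ from one of the two ends of the interval. Hence $\min([\nabla v]_\square,[\nabla w]_\square)\leq C\ell^{-d-\alpha}$, again by (iii) and (iv).

By~\eqref{e.zeta} and~\eqref{e.gauss}, Lemma~\ref{l.davie} applies on each of these cells to $s\nabla_i\hat u+(1-s)\nabla_i\tilde u$, with a constant $C\log R$. Here it matters that $F$ enters only the deterministic part of the drift. Let $K_\square$ be the resulting variables, summed over $i$ and integrated over $s\in[0,1]$. A union bound gives $\|\max_\square K_\square\|_q\leq C\log^2R$. By~\eqref{e.cell}, \eqref{e.zeta} and the Cauchy--Schwarz inequality,
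\[
|\partial X|\leq C\bigl(\max_\square K_\square\bigr)\,R^{\frac d2}(\log R)\,r^{-\frac d2}\ell^{-d-\alpha}.
\]
Since $\delta<\frac12$, the left side of~\eqref{e.pi} is therefore at most
\[
C\ell^{-d-\alpha}\bigl(R^{\alpha-\alpha\delta}+R^{\frac\alpha2}\log^3R\bigr)\leq CR^{-d+(d+1)\gamma-\alpha\delta}=CR^{-d-6\gamma}.
\]

\smallskip
\textit{Step 3. An approximate mean value property.} For the same points $z$, we show that
\begin{equation}\label{e.mvp}
\Bigl\|\bar\theta(z)-\sum_{y\in\Zd}P_\a(z;(t-\tau,y))\bar\theta(t-\tau,y)\Bigr\|_q\leq CR^{-5\gamma}(1+M).
\end{equation}
Let $\Lambda:=\Lambda_{R/16}(x)$ and $Q':=(t-\tau,t)\times\Lambda_{R/8}(x)$. If $w$ is $\a$-caloric in $Q'$, then $w\indc_\Lambda$ is $\a^z$-caloric up to a source supported next to the boundary of $\Lambda$. Duhamel's formula and Proposition~\ref{p.linear}(iv) give
\begin{equation}\label{e.local}
\Bigl|w(z)-\sum_{y\in\Lambda}\pi_z(y)w(t-\tau,y)\Bigr|\leq Ce^{-cR^\gamma}\int_{Q'}|w|.
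\end{equation}

We first apply this to $w:=\theta-\theta^\circ(z)$. This function satisfies $w(z)=\bar\theta(z)$ and $\E[w]=\bar\theta$. By~\eqref{e.zeta}, we have $\|w-\bar\theta\|_2\leq C\log R$ on $Q_{R/2}(z)$. We take the expectation in~\eqref{e.local}, and bound the covariance of $\pi_z(y)$ and $w(t-\tau,y)$ with~\eqref{e.pi}. The result is
\[
\Bigl|\bar\theta(z)-\sum_{y\in\Lambda}\E[\pi_z(y)]\bar\theta(t-\tau,y)\Bigr|\leq CR^{-6\gamma}\log R+CR^{-1}(1+M).
\]
By~\eqref{e.pi}, replacing $\E[\pi_z]$ with $\pi_z$ costs $CR^{-6\gamma}M$ in $L^q(\P)$. Finally, we apply~\eqref{e.local} to the $\a$-caloric function on $\Zd$ which equals $\bar\theta$ at time $t-\tau$. This function is bounded by $M$, and we obtain~\eqref{e.mvp}.

\smallskip
\textit{Step 4. Iteration over the scales.} Let $z_0=(t_0,x_0)$ satisfy $R<\rho(z_0)\leq2R$. Put $n:=\lceil R^{3\gamma}\rceil$ and
\[
\mathcal Z:=\bigl\{z=(t_0-k\tau,y)\,:\,0\leq k<n,\ y\in\Lambda_{R^{3/2}}(x_0),\ \rho(z)>R\bigr\}.
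\]
This set has at most $R^{2d}$ elements, and $\rho\leq R^2$ on it. We use~\eqref{e.mvp} with $q=(2d+1)/\gamma$ and a union bound. They provide \emph{one} realization of $\a$ for which the quantity inside the norm in~\eqref{e.mvp} is at most $R^{-4\gamma}(1+M)$ in absolute value, at every point of $\mathcal Z$.

We run the walk from $z_0$ in this fixed environment, and let $k$ be the first integer with $\mathsf X_{k\tau}\notin\mathcal Z$. Since $\bar\theta$ is deterministic and $k\leq n$,
\[
|\bar\theta(z_0)|\leq M(R)+M\,\mathbf P_{z_0}[\rho(\mathsf X_{k\tau})>R]+nR^{-4\gamma}(1+M).
\]
If $\rho(\mathsf X_{k\tau})>R$, there are two possibilities. In the first, the walk lies outside $\Lambda_{R^{3/2}}(x_0)$ at one of the first $n$ steps. This has probability at most $CR^{-1}$, by Proposition~\ref{p.linear}(iv). In the second, it lies in $\cU$ at each of these steps. This has probability at most $CR^{-\beta\gamma}$, by Lemma~\ref{l.survival} and because $n\tau\geq cR^{2+\gamma}$. We have shown that
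\[
M(2R)\leq M(R)+CR^{-\beta\gamma}(1+M).
\]
Summing over the scales $2^jR_1$, for a sufficiently large constant $R_1$, gives $M\leq M(R_1)+\frac14(1+M)$. By~\eqref{e.init}, this implies $M\leq\frac12M+C$.
\end{proof}

\section{The optimal hydrodynamic limit}\label{s.proof}

We first prove a comparison estimate and discretize the homogenized solution. We then combine Propositions~\ref{p.twoscale} and~\ref{p.boundary}.

Put $N:=1/\ep$, $U:=\Zd\cap ND$ and $\cU_N:=(0,N^2)\times U$, and let $\partial U$ be the external vertex boundary of $U$. As $D$ is a bounded Lipschitz domain, \eqref{e.density} holds with $\kappa=\kappa(D)$. Functions $\varphi$ which vanish outside $U$ satisfy $\|\varphi\|_{L^2(\Zd)}\leq CN\|\nabla\varphi\|_{L^2(\Zd)}$. We let $H^{-1}$ be the dual of this space of functions, equipped with the norm $\|\nabla\varphi\|_{L^2(\Zd)}$. The seminorm $\dot H^{1/2}$ always refers to the time variable:
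\[
\|G\|_{\dot H^{1/2}}^2:=\int_\R\int_\R\frac{\|G(t,\cdot)-G(s,\cdot)\|_{L^2}^2}{|t-s|^2}\,ds\,dt=c\int_\R|\omega|\,\|\hat G(\omega,\cdot)\|_{L^2}^2\,d\omega.
\]

\subsection{A comparison estimate}

The next lemma requires regularity of a majorant of the boundary data, and none of the data themselves. The use of half a time derivative is classical; see~\cite{Kap}.

\begin{lemma}\label{l.majorant}
Let $G\geq0$ be continuous and compactly supported on $\R\times\Zd$. Suppose that $\partial_tw-\nabla\cdot\a\nabla w=k$ in $\cU_N$, and that $|w|\leq G$ on $(0,N^2)\times\partial U$. Then
\[
\|w\|_{L^2(\cU_N)}\leq\|G\|_{L^2}+CN\Bigl(\|\nabla G\|_{L^2}+\|G\|_{\dot H^{1/2}}+\|w(0,\cdot)\|_{L^2(U)}+\|k\|_{L^2((0,N^2);H^{-1})}\Bigr).
\]
\end{lemma}

\begin{proof}
The energy estimate controls the solution with the same source and initial condition and with zero lateral data. After subtracting it, we may assume that $k=0$ and that $w(0,\cdot)=0$ in $U$.

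Extend $\a$ to all times. Let $H\geq0$ be caloric in $\R\times U$, equal to $G$ outside $U$, and zero at sufficiently negative times. The maximum principle gives $|w|\leq H$ in $\cU_N$. To estimate $H$ we may assume, after a mollification, that $G$ is smooth in time.

For $\varphi\in L^2(\R\times U)$, let $v\in L^2$ solve $-\partial_tv-\nabla\cdot\a\nabla v=\varphi$ in $\R\times U$ and vanish outside $U$. Then $\|\nabla v\|_{L^2}+\|\partial_tv\|_{L^2(\R;H^{-1})}\leq CN\|\varphi\|_{L^2}$. By Plancherel's theorem, $\|v\|_{\dot H^{1/2}}^2\leq C\|\nabla v\|_{L^2}\|\partial_tv\|_{L^2(\R;H^{-1})}$. Therefore
\[
\int(H-G)\varphi=-\int v\,\partial_tG-\int\nabla v\cdot\a\nabla G\leq CN\|\varphi\|_{L^2}\bigl(\|G\|_{\dot H^{1/2}}+\|\nabla G\|_{L^2}\bigr).\qedhere
\]
\end{proof}

\subsection{Discretization of the homogenized solution}

In this subsection, $\partial_x$ denotes the gradient in the continuum. We need only the standard estimate
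\[
\|\partial_t\bar u\|_{L^2(Q)}+\|\bar u\|_{L^2(I;H^2(D))}\leq C\bigl(1+\|f\|_{H^2(Q)}\bigr);
\]
see~\cite[Proposition 4.1]{AD}. The first term is bounded by testing~\eqref{e.hom} with $\bar u-f$ and with $\partial_t(\bar u-f)$. The second is then bounded by the elliptic $H^2$ estimate at each time~\cite[Section 8.4]{Giu}. By a Sobolev extension in space, a reflection in time and a cutoff, we extend $\bar u$ to a compactly supported function on $\R^{1+d}$ which satisfies the same bound.

We pass to microscopic variables by setting
\[
\bar u_N(t,x):=N\bar u(-1+t/N^2,x/N).
\]
We define $f_N$, $\tilde f_N$ and $u$ from $f$, $\tilde f_\ep$ and $u^\ep$ in the same way. After a time shift of the noise, $u$ solves~\eqref{e.langevin} in $\cU_N$ with data $\tilde f_N$. Put $\cN:=N^{d/2}(1+\|f\|_{H^2(Q)})$. For $g\in\{\bar u_N,f_N\}$ and $z\in\R^{1+d}$, scaling and Plancherel's theorem give
\begin{equation}\label{e.reg}
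\begin{gathered}
\|\partial_tg\|_{L^2}+\|\partial_x^2g\|_{L^2}+N^{-1}\|\partial_xg\|_{L^2}+\|\partial_xg\|_{\dot H^{1/2}}+\sup_t\|\partial_xg(t,\cdot)\|_{L^2}\leq C\cN,\\
\|\partial_xg(\cdot+z)-\partial_xg\|_{L^2}\leq C|z|\,\cN.
\end{gathered}
\end{equation}
For $x\in\Zd$, we define
\[
\bar v(t,x):=\int_{x+[-\frac12,\frac12]^d}\bar u_N(t,y)\,dy,\qquad G(t,x):=\int_{x+[-3,3]^d}\bigl(|\partial_x\bar u_N|+|\partial_xf_N|\bigr)(t,y)\,dy.
\]
When $L$ is large compared to $N$, we may regard $\bar v$ as a function on $\R\times\T$ and define $\xi$ and $F$ by~\eqref{e.F}.

\begin{lemma}\label{l.discrete}
For all sufficiently large $L$, depending on $N$, $V$ and $\bar v$, the following hold.
\begin{enumerate}
\item[(i)] The field $\xi$ satisfies~\eqref{e.xi} with $C\cN$ in place of $\cN$, and
\[
N^{-1}\|G\|_{L^2}+\|\nabla G\|_{L^2}+\|G\|_{\dot H^{1/2}}+\|G(0,\cdot)\|_{L^2}\leq C\cN.
\]
\item[(ii)] We have $|\tilde f_N-\bar v|\leq CG$ on $\{0\}\times U$, and at every $(t,x)$ such that $0<t<N^2$ and $x+[-1,1]^d$ meets $\partial(ND)$.
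\item[(iii)] We have $\|F\|_{L^2((0,N^2);H^{-1})}\leq C\cN$.
\end{enumerate}
\end{lemma}

\begin{proof}
The components of $\xi$ are local averages of those of $\partial_x\bar u_N$, and taking absolute values does not increase differences. Hence (i) follows from~\eqref{e.reg}.

For (ii), the Poincar\'e inequality shows that $|\tilde f_N-\bar v|$ is at most $CG$ plus a constant times the integral of $|f_N-\bar u_N|$ over $x+[-3,3]^d$. At time $0$, the function $f_N-\bar u_N$ vanishes on $ND$, which occupies a fixed fraction of this cube if $x\in U$. At later times it has zero trace on $\partial(ND)$. Its products with $\indc_{ND}$ and with $1-\indc_{ND}$ then belong to $H^1$, and each vanishes on a fixed fraction of the cube. In both cases the Poincar\'e inequality bounds the integral by $CG$.

For (iii), let $F_0(t,x)$ be the integral of $\partial_t\bar u_N-\partial_x\cdot D_p\bar\sigma(\partial_x\bar u_N)$ over the unit cube centered at $x$. Let $A_i(t,x)$ be the average of the $i$-th component of $D_p\bar\sigma(\partial_x\bar u_N)$ over the face of this cube between $x$ and $x+e_i$. The divergence theorem gives
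\[
F=F_0+\nabla\cdot\bigl(A-D_p\bar\sigma(\xi)\bigr)+\nabla\cdot\bigl(D_p\bar\sigma(\xi)-D_p\sigma_L(\xi)\bigr).
\]
By~\eqref{e.reg}, $\|F_0\|_{L^2}\leq C\cN$. In $\cU_N$, the function $F_0$ vanishes unless the unit cube meets $\partial(ND)$. Such a site is within a distance $C$ of $\Zd\setminus U$, so $|\varphi(x)|\leq C\sum_{\Lambda_C(x)}|\nabla\varphi|$ for every $\varphi$ which vanishes outside $U$. This gives the required bound for $F_0$.

Next, the trace and Poincar\'e inequalities give $|A-D_p\bar\sigma(\xi)|(t,x)\leq C\|\partial_x^2\bar u_N(t,\cdot)\|_{L^2(x+[-2,2]^d)}$. Hence $\|A-D_p\bar\sigma(\xi)\|_{L^2}\leq C\cN$. Finally, $\xi$ is bounded and does not depend on $L$, so the last term tends to zero uniformly as $L\to\infty$.
\end{proof}

\subsection{Proofs of Theorems~\ref{t.upper} and~\ref{t.lower}}

The passage from microscopic to macroscopic variables multiplies $L^2$ norms by $N^{-2-d/2}$. For $\|h\|_{L^2}\leq1$, the energy estimate and the Poincar\'e inequality give $\|\partial_hu\|_{L^2(\cU_N)}\leq CN^2$. By~\eqref{e.gauss}, for every deterministic $g\in L^2(Q)$,
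\begin{equation}\label{e.conc}
\Bigl|\|u^\ep-g\|_{L^2(Q)}-\E\bigl[\|u^\ep-g\|_{L^2(Q)}\bigr]\Bigr|\leq\O_2\bigl(C\ep^{\frac d2}\bigr).
\end{equation}
It remains to estimate the expectation.

\begin{proof}[Proof of Theorem~\ref{t.upper}]
Fix $L$ large enough for Lemma~\ref{l.discrete}. Let $\tilde u$ and $m$ be associated with $\bar v$ as in Section~\ref{s.twoscale}, and let $\hat u$ be as in Proposition~\ref{p.boundary}. Consider
\[
w:=u-\hat u+(m-\bar v).
\]
On the parabolic boundary of $\cU_N$, we have $w=\tilde f_N-\bar v$. In $\cU_N$, for the environment $\a:=\int_0^1V''(s\nabla u+(1-s)\nabla\hat u)\,ds$,
\[
\partial_tw-\nabla\cdot\a\nabla w=-F+\nabla\cdot\bigl(\mathbf g-\a\nabla(m-\bar v)\bigr).
\]
Proposition~\ref{p.twoscale} and Lemmas~\ref{l.majorant} and~\ref{l.discrete} therefore give, almost surely,
\[
\|w\|_{L^2(\cU_N)}\leq CN\mu(N)\cN.
\]
By Proposition~\ref{p.boundary}, Lemma~\ref{l.dirichlet} and~\eqref{e.gauss}, we have $\|\hat u(z)-m(z)\|_2\leq C\mu(N)$ for every $z\in\cU_N$. Since $u-\bar v=w+(\hat u-m)$, we deduce that
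\begin{equation}\label{e.lattice}
\E\bigl[\|u-\bar v\|_{L^2(\cU_N)}\bigr]\leq CN\mu(N)\cN.
\end{equation}
This is the estimate in the lattice norm.

Two more terms appear in the continuum norm. At the sites outside $U$ whose unit cube meets $ND$, we have $|u-\bar v|\leq CG$, and these contribute at most $CN\cN$. The piecewise constant extension of $\bar v$ differs from $\bar u_N$ in $L^2$ by at most $C\|\partial_x\bar u_N\|_{L^2}\leq CN\cN$. Adding these to~\eqref{e.lattice} and multiplying by $N^{-2-d/2}$ gives
\[
\E\bigl[\|u^\ep-\bar u\|_{L^2(Q)}\bigr]\leq C\bigl(1+\|f\|_{H^2(Q)}\bigr)\ep\,\mu(1/\ep).
\]
Together with~\eqref{e.conc}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.lower}]
There is a constant $A$ such that, in any environment and for any $s\geq1$, the walk started at $z=(t,x)$ stays in $\Lambda_{A\sqrt s}(x)$ up to time $s$ with probability at least $\frac12$. Indeed, by Proposition~\ref{p.linear}(iv), we may choose $A$ so that the displacement during any fixed time $s'\leq s$ exceeds $\frac A2\sqrt s$ with probability at most $\frac14$. By the strong Markov property at the exit time, the probability of exiting is then at most $\frac13$.

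Let $z\in\cU_N$ and $1\leq s<\rho(z)^2/A^2$. The kernel in~\eqref{e.du} then gives mass at least $\frac12$ to $\Lambda_{A\sqrt s}(x)$ at time $t-s$, and so does its expectation. By the second inequality in~\eqref{e.gauss} and the Cauchy--Schwarz inequality,
\[
\var[u(z)]\geq2\int_0^t\sum_y\E\bigl[P^U(z;(t-s,y))\bigr]^2ds\geq c\int_1^{\rho(z)^2/A^2}s^{-\frac d2}\,ds.
\]
For large $N$, we have $\rho\geq cN$ on a fixed fraction of $\cU_N$. Hence $\E[\|u^\ep-g\|_{L^2(Q)}^2]\geq c\ep^2\mu(1/\ep)^2$. By~\eqref{e.conc}, the variance of $\|u^\ep-g\|_{L^2(Q)}$ is at most $C\ep^d$, which is negligible compared to $\ep^2\mu(1/\ep)^2$ for every $d\geq2$. Thus $\E[\|u^\ep-g\|_{L^2(Q)}]\geq c\ep\mu(1/\ep)$ for small $\ep$. A second use of~\eqref{e.conc} completes the proof.
\end{proof}

\section{$C^{2,1}$-regularity of the surface tension}\label{s.sigma}

This section uses only Lemma~\ref{l.davie} and the moment bounds of Proposition~\ref{p.corrector}. We now indicate the dependence of $\a$, $\psi$ and $\Xi$ on the slope and on the direction.

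\begin{proof}[Proof of Theorem~\ref{t.sigma}]
Fix $p\neq p'$ and unit vectors $e,e'$. Let $\psi^*$ be the stationary solution with zero spatial average of
\[
-\partial_t\psi^*=\nabla\cdot(\a_{p'}\Xi^*),\qquad\Xi^*:=e'+\nabla\psi^*.
\]
Testing with $\psi^*$ gives $\|\Xi^*(0)\|_2\leq C$. Differentiating the formula for $D_p\sigma_L$ gives $D_p^2\sigma_L(p)e=\E[\a_p\Xi_{p,e}]$. By stationarity and the two corrector equations,
\begin{align*}
\E[\Xi^*\cdot\a_p\Xi_{p,e}]&=e'\cdot D_p^2\sigma_L(p)e-\E[\psi^*\,\partial_t\psi_{p,e}],\\
\E[\Xi^*\cdot\a_{p'}\Xi_{p,e}]&=\E[\Xi^*\cdot\a_{p'}e]+\E[\psi_{p,e}\,\partial_t\psi^*].
\end{align*}
We subtract these identities and use that $\E[\psi^*\psi_{p,e}]$ is constant in time. The same computation with $p'$ in place of $p$ identifies $\E[\Xi^*\cdot\a_{p'}e]$ as $e'\cdot D_p^2\sigma_L(p')e$. Therefore
\begin{equation}\label{e.hess}
e'\cdot\bigl(D_p^2\sigma_L(p)-D_p^2\sigma_L(p')\bigr)e=\E\bigl[\Xi^*\cdot(\a_p-\a_{p'})\Xi_{p,e}\bigr].
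\end{equation}
Let $p_s:=p'+s(p-p')$ and $e'':=(p-p')/|p-p'|$. Componentwise,
\[
\a_p-\a_{p'}=|p-p'|\int_0^1V'''(p_s+\nabla\phi_{p_s})\,\Xi_{p_s,e''}\,ds.
\]
By stationarity, we may integrate the right side of~\eqref{e.hess} over a cell $\square$. With $K_\square^s$ the variable of Section~\ref{s.corrector} for the slope $p_s$, its absolute value is at most
\[
C|p-p'|\int_0^1\E\bigl[K_\square^s\,[\Xi^*]_\square\,[\Xi_{p_s,e''}]_\square\,[\Xi_{p,e}]_\square\bigr]ds\leq C|p-p'|.
\]
The last inequality follows from H\"older's inequality with exponents $(6,2,6,6)$, from~\eqref{e.cell} and from Proposition~\ref{p.corrector}. The functions $D_p^2\sigma_L$ are thus bounded and Lipschitz, uniformly in $L$ and in the mollification of $V$. The Arzel\`a--Ascoli theorem gives the same bounds for $D_p^2\bar\sigma$.
\end{proof}

\end{document}
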